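\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Centered maximal functions under nonnegative Ricci curvature]
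{The endpoint gradient bound for the centered maximal operator
under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the centered Hardy--Littlewood maximal operator on a
complete Riemannian $n$-manifold with nonnegative Ricci curvature
satisfies $\|\nabla Mf\|_1\le C_n\|\nabla f\|_1$, together with the
corresponding variation bound. This answers the question of Haj{\l}asz
and Onninen on all such manifolds. No bound on sectional curvature,
injectivity radius or volume collapse is assumed. A heat-flow identity
assigns summable prices to the scales at which level sets fail to be
flat. Concentration in geodesic directions cancels the fine structure
at a maximizing radius, including the contribution of the cut locus.
A growth criterion then sums all scales without comparing their
directions. The estimate fails on hyperbolic space.
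\end{abstract}
\maketitle

\section{Introduction}

We establish the $W^{1,1}$ gradient estimate for centered maximal
averages over geodesic balls on every complete manifold with
$\Ric\ge0$. The constant depends on the dimension alone.

On $\R^n$, the gradient bound for $p>1$ is due to
Kinnunen~\cite{Kin}, and the case $p=1$ is Question~1 of
Haj{\l}asz--Onninen~\cite{HO}. For the centered operator it was
answered by Kurka~\cite{Kurka} on the line, by OpenAI~\cite{OpenAI}
in the plane and by Long~\cite{Long} in every dimension. On the round
sphere, Carneiro--Gonz\'alez-Riquelme~\cite{CGR} treat polar inputs
and the uncentered operator. We know of no earlier endpoint bound for
the centered operator and general inputs on a curved manifold, even
the sphere.

Let $X$ be a complete connected Riemannian manifold without boundary,
of dimension $n\ge2$, with $\Ric\ge0$. Write $|E|$ for volume,
$V(x,r)=|B(x,r)|$, and $d_\Sigma$ for the distance to a point or closed
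set $\Sigma$. Functions in $BV(X)$ are integrable. Put
\[
 Mf(x)=\sup_{r>0}\fint_{B(x,r)}|f|.
\]

\begin{theorem}\label{thm:main}
Every $f\in BV(X)$ satisfies
\[
 Mf\in BV_{\rm loc}(X),\qquad |D(Mf)|(X)\le C_n|Df|(X).
\]
If $f\in W^{1,1}(X)$, then $Mf\in W^{1,1}_{\rm loc}(X)$ and
$\|\nabla Mf\|_1\le C_n\|\nabla f\|_1$.
\end{theorem}
\begin{proof}
Corollary~\ref{cor:lip} treats compactly supported Lipschitz inputs.
Appendix~\ref{app:BV} passes to $BV$ and proves absolute continuity
for Sobolev inputs.
\end{proof}

\begin{corollary}
One constant $C_n$ serves for the sphere $S^n$, all flat $n$-tori, all
smooth closed convex hypersurfaces in $\R^{n+1}$ and all complete
Ricci-flat $n$-manifolds. If $E\subset X$ has finite volume and
perimeter, then $\int_0^1\Per(\{M\1_E>t\})\,dt\le C_n\Per(E)$.
\end{corollary}
\begin{proof}
These manifolds have $\Ric\ge0$. The last assertion follows by coarea.
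\end{proof}

The proofs in \cite{OpenAI,Long} compare gradient directions across
scales and integrate by parts against constant vectors. We replace
that step by Theorem~\ref{thm:growth}, which charges growth of $Mf$ to
nearby level sets of $f$; for level-set arguments in the uncentered
problem see \cite{Weigt}. Flatness is measured by the Gaussian quantile
of the heat flow, a function used for isoperimetric stability by
Mossel--Neeman~\cite{MN}. Heat-flow rigidity of perimeter blow-ups
appears in \cite{ABS}.

Section~\ref{sec:cancel} adapts the balanced kernels, shell anchors and
comparison across inactive scales of \cite{OpenAI} and
\cite[Sections~4--5]{Long}, including Long's concentration in gradient
values. Two further effects must be controlled here. The polar density
can drop at the cut locus, and a maximizing ball can touch a jump far
larger than the oscillation inside it.

\subsection{Standard estimates}
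Constants $c,C$ depend only on $n$ unless a subscript is shown. Fix a
center $y$. For almost every $z$, let $\theta\in T_yX$ be the initial
direction of the minimizing geodesic to $z$. Geodesics have unit speed.
Let $J(s,\theta)$ be the polar volume density, extended by zero past
the cut point. Write $P_\tau=e^{\tau\Delta}$, let $\Phi$ be the standard
normal distribution function, and put $I=\Phi'\circ\Phi^{-1}$.
\begin{enumerate}[label=(F\arabic*)]
\item \emph{Comparison.} The function $s^{1-n}J$ is nonincreasing in
$s$. Hence volume is doubling, and $M$ has weak type $(1,1)$ and strong
type $(2,2)$. Off $\Sigma$, $\Delta d_\Sigma\le(n-1)/d_\Sigma$ as measures.
\item \emph{Segments and cutoffs} \cite{CC}. For $e\ge0$, the mean over
$y,z\in B(x,r)$ of $\int_{[y,z]}e$ is at most $Cr\fint_{B(x,2r)}e$.
There are smooth cutoffs $\zeta$, equal to one on $B(x,2r)$ and
supported in $B(x,3r)$, with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$.
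\item \emph{Poincar\'e and Morrey} \cite{Buser,HK}. For $B=B(x,r)$
and $y,z\in B$,
\[
 \fint_B|U-U_B|\le Cr\fint_B|\nabla U|,\qquad
 |U(y)-U(z)|\le C\sqrt{r\,d(y,z)}
 \Bigl(\fint_{5B}|\nabla U|^{2n}\Bigr)^{\frac1{2n}}.
\]
\item \emph{Excess} \cite{AG}. If $d(z_-,z_+)=2$, $o$ is a midpoint and
$\omega\le1/4$, then $d_{z_-}+d_{z_+}-2\le C\omega^{n/(n-1)}$ on
$B(o,\omega)$.
\item \emph{Heat bounds} \cite{LY}. The heat kernel at $x$ is at most
$C/V(x,\sqrt\tau)$, and $\tau^{n/2}P_\tau w$ is nondecreasing in $\tau$
for $w\ge0$. Laplacian comparison gives $P_\tau(d_x^2)(x)\le2n\tau$.
\item \emph{Gradient bounds} \cite{BL}, \cite[Sections~8.5--8.6]{BGL}.
One has $|\nabla P_\tau w|\le P_\tau|\nabla w|$. For $0\le w\le1$,
\[
 \sqrt{2\tau}\,|\nabla P_\tau w|\le I(P_\tau w)
 \le P_\tau\sqrt{I(w)^2+2\tau|\nabla w|^2},
\]
where the first inequality needs no regularity of $w$.
\end{enumerate}
For Lipschitz $w\ge0$, (F1) shows that on each ray
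\begin{equation}\label{eq:mono}
 s\longmapsto (wJ)(s)-C\int_{1/8}^s(w+|\nabla w|)J
 \quad\text{is nonincreasing for }s\ge1/8.
\end{equation}
Consequently
\begin{equation}\label{eq:trace}
 (wJ)(s)\le C\int_{s-\delta}^s(\delta^{-1}w+|\nabla w|)J
 \qquad(s\ge1/4,\ 0<\delta\le1/8).
\end{equation}

The \emph{soft ball} $T_\rho$ of width $\iota$ is the mean of
$\1_{B(y,s)}$ over $|s-\rho|<\iota$. Spheres and cut loci are null.
For bounded $w$, the integral $\int T_\rho w$ is therefore $C^1$ in
$(y,\rho)$, with
\begin{equation}\label{eq:soft}
 \partial_\rho\!\int T_\rho w=\int kw,\qquad
 \nabla_y\!\int T_\rho w=\int kw\,\theta,\qquad
 k=(2\iota)^{-1}\1_{\{|d_y-\rho|<\iota\}}.
\end{equation}
Subtract the mean, use \eqref{eq:trace} and (F3), and let
$\iota\to0$. For Lipschitz $f$ this gives
\begin{equation}\label{eq:avggrad}
 \Bigl|\nabla_y\fint_{B(y,r)}f\Bigr|\le C\fint_{B(y,2r)}|\nabla f|.
\end{equation}

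\section{A growth criterion for the endpoint}\label{sec:master}
Until Appendix~\ref{app:BV}, $f\ge0$ is nonconstant, Lipschitz and
compactly supported, and $F=Mf$. By \eqref{eq:avggrad}, $F$ is Lipschitz.

\begin{definition}
Let $g>0$ and $0<c_*\le1/10$. A point $x$ has \emph{growth $g$ with
aperture $c_*$} if there are a geodesic $\gamma$ from $x$ and numbers
$0<s_-<s_+$ with the following properties, where $\mu(s)$ is a median
of $f$ on $B(\gamma(s),c_*s)$:
\begin{enumerate}
\item $F>F(x)+gs$ on $B(\gamma(s),3c_*s)$ for $s_-\le s\le s_+$;
\item $\mu(s)<F(x)+gs$ for $(1-c_*)s_-\le s\le s_-$;
\item $\mu(s_+)\ge F(x)+gs_+$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:growth}
Let $g$ be a Borel function on a Borel set $S$. If every $x\in S$ has
growth $g(x)$ with aperture $c_*$, then
$\int_Sg\le C_{c_*}\|\nabla f\|_1$.
\end{theorem}
\begin{proof}
Put $\varrho(z)=\dist(z,\{F\le f(z)\})$. Fix $x\in S$ and write
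$\lambda=F(x)$, $g=g(x)$. Descending along the sequence $(1-c_*)^is_+$,
we find $s\in(s_-,s_+]$ and $s'=(1-c_*)s$ with
$\mu(s)\ge\lambda+gs$ and $\mu(s')<\lambda+gs'$.
Both median balls lie in $B=B(\gamma(s),2c_*s)$. Poincar\'e's
inequality for $f$ truncated to $[\lambda+gs',\lambda+gs]$ gives
\[
 g\le C\fint_B|\nabla f|\,\1_{\{\lambda<f<\lambda+gs\}}.
\]
For $z\in B$ with $\lambda<f(z)<\lambda+gs$, the set $\{F\le f(z)\}$
contains $x$ and misses $B(z,c_*s)$. Thus
$c_*s\le\varrho(z)\le d(x,z)\le2s$, and
\[
 g(x)\le C_{c_*}\int_{\{0<\varrho<\infty\}}|\nabla f(z)|\,
 \frac{\1_{\{d(x,z)\le2\varrho(z)/c_*\}}}{V(z,\varrho(z))}\,dz.
\]
Integrate in $x$ and use doubling.
\end{proof}

\subsection{Heights, cells and prices}
Fix the exponents
\[
 \nu=\frac1{(n-1)(3n+1)},\qquad \beta=\frac1{16(n+1)},\qquad
 \alpha=\frac{\beta^2\nu}{64n}.
\]
For $t\in\R$ put $E_t=\{f>t\}$ and define the \emph{height}
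\[
 b_s^t=\sqrt2\,s\,\Phi^{-1}(P_{s^2}\1_{E_t}).
\]
It is nonincreasing in $t$ and, by (F6), $1$-Lipschitz on $X$. For a
Euclidean half-space it is the signed distance. Given $K_0\ge10$, put
\[
 Q^t(y,s)=\1_{\{|b_s^t|\le K_0s\}}
 \bigl(1-|\nabla b_s^t|^2+s^2|\Hess b_s^t|^2+|\partial_sb_s^t|^2\bigr).
\]
If $E_t$ is null or conull, then $b_s^t=\mp\infty$ and $Q^t=0$.
Proposition~\ref{prop:carleson} and coarea give
\begin{equation}\label{eq:carleson}
 \int_\R\int_0^\infty\!\!\int_XQ^t\,dy\,\frac{ds}{s^2}\,dt
 \le C_{K_0}\|\nabla f\|_1.
\end{equation}

A \emph{cell} is a pair $(x_0,R)$, where $R\in1.001^{\mathbb Z}$ and
$x_0$ belongs to a fixed maximal $10^{-3}R$-separated set. Every $x$
with $F(x)>f(x)$ has a maximizing radius $r\in(0,\infty)$. Indeed, the
averages are eventually constant if $X$ is compact, and otherwise tend
to zero since $X$ has infinite volume. Partition $\{F>f\}$ into Borel
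sets $S=S(x_0,R)\subset B(x_0,10^{-3}R)$ whose points have a maximizing
radius in $[R,1.001R]$.

Within a cell we always rescale distance and volume so that $R=1$ and
$V(x_0,1)=1$. The \emph{price} of a level is then
\[
 p_t=\int_0^1s^{\alpha-2}\int_{B(x_0,K_0)}Q^t(y,s)\,dy\,ds.
\]

\begin{theorem}\label{thm:local}
There are dimensional constants $K_0,c_*,C$ with the following
property. For every cell and every $A>\int p_t\,dt$, there are $g>0$
and a Borel set $S'\subset S$, all of whose points have growth $g$ with
aperture $c_*$, such that
\[
 \int_S|\nabla F|\le C(g|S'|+A).
\]
\end{theorem}
The proof occupies Sections~\ref{sec:geo}--\ref{sec:growth}.

\begin{corollary}\label{cor:lip}
One has $\|\nabla F\|_1\le C\|\nabla f\|_1$.
\end{corollary}
\begin{proof}
Almost everywhere on $\{F=f\}$ the two gradients agree. Undoing the
normalization multiplies the cell estimate by $V(x_0,R)/R$ and turns
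the growth into $g/R$. Theorem~\ref{thm:growth} sums the growth terms.
The price term of a cell becomes
\[
 \int_\R\int_0^R(s/R)^\alpha\int_{B(x_0,K_0R)}Q^t\,dy\,\frac{ds}{s^2}\,dt,
\]
plus an arbitrarily small amount. For each $R$ these balls have bounded
overlap. Sum over $R\ge s$ and apply \eqref{eq:carleson}.
\end{proof}

\subsection{The relevant levels of a cell}
Fix a smooth nondecreasing $\chi$, equal to $0$ on $[-\infty,-1]$ and
to $1$ on $[1,\infty]$. Put
\[
 \chi_\delta^t=\chi(b_\delta^t/\delta),\qquad
 f_\delta=\int_0^\infty\chi_\delta^t\,dt,\qquad
 \cN_\delta^t(Z)=\int_Z\bigl(|\nabla\chi_\delta^t|
       +\delta^{-1}|\1_{E_t}-\chi_\delta^t|\bigr).
\]
The next lemma is proved in Appendix~\ref{app:price}. Its constants do
not depend on $K_0$.

\begin{lemma}\label{lem:layers}
Let $Z\subset B(x_0,5)$ be Borel and $0<\delta\le s\le1$. Then
$\cN_\delta^t(Z)\le C\delta^{-\alpha}(1+p_t)$. If $|b_s^t|>5s$ on $Z$, then
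\[
 \cN_\delta^t(Z)\le C\delta^{-\alpha}p_t,\qquad
 \int_Z\bigl(|\1_{E_t}-\1_{\{b_s^t>0\}}|
      +|\chi_\delta^t-\1_{\{b_s^t>0\}}|\bigr)\le Cp_t.
\]
\end{lemma}

Let $s_0=10^{-3}$. The position $h_t=-b_{s_0}^t(x_0)$ is nondecreasing
in $t$. Let $t_1,t_2,t_3$ be the infima of the levels with
$h_t\ge-0.9$, $h_t\ge0.9$ and $h_t\ge1.1$, respectively. Set
\[
 m=t_3-t_1,\qquad L=m+A,\qquad
 \Omega=B(x_0,0.01),\qquad B_0=B(x_0,1.05).
\]
Lemma~\ref{lem:layers} with $s=s_0$ gives
\begin{equation}\label{eq:levels}
 \int_{B_0}(f-t_3)_++\int_{B(x_0,0.8)}\bigl[(f-t_2)_++(t_1-f)_+\bigr]\le CA.
\end{equation}
In particular $F\ge t_1-CA$ on $\Omega$. For $f^+=(f-t_1)_+$,
$f_\delta^+=\int_{t_1}^\infty\chi_\delta^t\,dt$ and $\delta\le s_0$,
it also gives
\begin{equation}\label{eq:plus}
 \int_{B_0}\bigl(f_\delta^++|\nabla f_\delta^+|
   +\delta^{-1}|f^+-f_\delta^+|\bigr)\le C\delta^{-\alpha}L.
\end{equation}

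\section{Almost affine functions along geodesics}\label{sec:geo}
In this section $b$ is smooth and $|\nabla b|\le1$. The integral
Toponogov estimates of \cite{CC} concern most geodesics. We need an
estimate for every minimizing geodesic from a given point.

\begin{lemma}\label{lem:slope}
Let $H=\sup_{\sigma\le10\ell}\fint_{B(y,\sigma)}|\Hess b|$. Every
minimizing geodesic $\gamma$ of length $\ell$ from $y$ satisfies
\[
 |b(\gamma(\ell))-b(y)-\ell\,\gamma'(0)\cdot\nabla b(y)|
 \le C\ell(\ell H)^\nu.
\]
\end{lemma}
\begin{proof}
It suffices to prove this bound for
$|b(y)+b(\gamma(\ell))-2b(\gamma(\ell/2))|$: divide by the length and
sum over the lengths $2^{-i}\ell$. Scale to $\ell=2$, and call the
endpoints $z_\pm$ and the midpoint $o$. Let $\omega\le1/4$. Choose a
Lipschitz probability density $\zeta$ supported in $B(o,\omega)$, with
$\zeta+\omega|\nabla\zeta|\le C/V(o,\omega)$.

For $z_\pm'\in B(z_\pm,\omega^2)$, (F4) gives
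$|d_{z_-'}+d_{z_+'}-2|\le C\omega^{n/(n-1)}$ on $B(o,\omega)$.
Integration by parts yields
\[
 \Bigl|\int\zeta\,\nabla(d_{z_-'}+d_{z_+'})\cdot\nabla b\Bigr|
 \le C(\omega^{1/(n-1)}+\omega^{-n}H).
\]
For almost every $z\in B(o,\omega)$, comparison of the final and mean
slopes of $b$ along $[z_\pm',z]$ gives
\[
 |\nabla d_{z_\pm'}(z)\cdot\nabla b(z)-b(o)+b(z_\pm)|
 \le C\omega+\int_{[z_\pm',z]}|\Hess b|.
\]
Averaging in $z_\pm'$ and $z$ by (F2), we obtain
\[
 |2b(o)-b(z_-)-b(z_+)|\le C(\omega^{1/(n-1)}+\omega^{-3n}H).
\]
Take $\omega=H^{1/(3n+1)}$. If this exceeds $1/4$, the Lipschitz bound
suffices.
\end{proof}

\begin{lemma}\label{lem:long}
For each $\omega\in(0,1)$ there is $\omega'>0$ with the following
property. If $\fint_{B(y,\ell)}(1-|\nabla b|^2+\ell|\Hess b|)\le\omega'$,
then $b$ increases by at least $(1-\omega)\ell$ along some minimizing
geodesic of length $\ell$ from $y$.
\end{lemma}
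\begin{proof}
Let $\ell=1$ and suppose not. Then
$\varphi=(b-b(y)-(1-\omega/2)d_y+\omega/4)_+$ has compact support in
$B(y,1)$, is at most one, and is positive on $B(y,\omega/8)$. Hence
\[
 \frac\omega2V(y,\omega/8)-\int_{B(y,1)}(1-|\nabla b|^2)
 \le\int_{B(y,1)}\nabla\varphi\cdot\nabla b\le\int_{B(y,1)}|\Delta b|.
\]
For small $\omega'$ this contradicts doubling.
\end{proof}

\begin{lemma}\label{lem:integrate}
Let $d(x,y)=s$ and $b(y)-b(x)\ge(1-\omega)s$, with $0<\omega\le1$.
Let $0\le u\le1$ and $e\ge0$. If $U$ is Lipschitz on $B(x,10s)$, and on
that ball
\[
 |\nabla U|\le1+e,\qquad \nabla U\cdot\nabla b\ge u-e,\qquad
 \fint e^{2n}\le\omega^{2n},
\]
then $U(y)-U(x)\ge(u-C\omega^{1/(8n)})s$.
\end{lemma}
\begin{proof}
Put $\eta=\omega^{1/(4n)}$. Every minimizing segment $\gamma$ from
$B(x,\eta s)$ to $B(y,\eta s)$ has
$\int|\gamma'-\nabla b|^2\le2\int(1-\gamma'\cdot\nabla b)\le C\eta s$.
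Along almost every such segment, $U$ therefore increases by at least
$us-C\sqrt\eta\,s-3\int_\gamma e$. By (F2), the mean of $\int_\gamma e$
is at most $C\eta^{-2n}\omega s=C\sqrt\omega\,s$. By (F3), moving the
endpoints to $x$ and $y$ costs $C\sqrt\eta\,s$.
\end{proof}

\section{Concentration in geodesic directions}
Fix a cell. Let $\zeta$ be a cutoff from (F2), equal to one on
$B(x_0,0.02)$ and supported in $B(x_0,0.03)$. Call a closed set
$\Sigma$ \emph{admissible} if $D=d_\Sigma$ takes values in $[1/2,2]$
on $B(x_0,0.03)$, and write $\xi=-\nabla D$. Since $\Delta D\le C$
there and $|\int\zeta\Delta D|\le C$, the measure $\zeta\Delta D$ has
bounded mass. Thus every Lipschitz $U$ satisfies
\begin{equation}\label{eq:ibp}
 \Bigl|\int\zeta\,\nabla D\cdot\nabla U\Bigr|\le C\sup_{B(x_0,0.03)}|U|.
\end{equation}

For $G\ge0$ and compactly supported Lipschitz $w$, define in polar
coordinates at $y$
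\[
 \cO_{\Sigma,\sigma}[G,w](y)=\int|\theta-\xi(y)|
 \Bigl(\int_{|s-D(y)|\le\sigma}GJ\,ds+\osc_{|s-D(y)|\le\sigma}wJ\Bigr)d\theta.
\]
The oscillation includes all drops of $J$.

\begin{lemma}\label{lem:sweep}
For admissible $\Sigma$ and $0<\sigma\le1/8$,
\[
 \int_\Omega\cO_{\Sigma,\sigma}[G,w]
 \le C\sigma^{1/2}\bigl(\|G\|_1+\|w\|_1+\|\nabla w\|_1\bigr).
\]
\end{lemma}
\begin{proof}
We may assume $w\ge0$. Put $\widetilde G=G+w+|\nabla w|$. For a
Lipschitz function $\Theta$ and $v\in L^1$, the function
$U(y)=\int v(z)\Theta(d(y,z)-D(y))\,dz$ satisfies
\[
 \nabla D\cdot\nabla U=-\frac12\int v\,\Theta'(d_y-D(y))\,|\theta-\xi|^2.
\]
We apply \eqref{eq:ibp} twice. First let $v=\widetilde G$, and let
$\Theta_1$ be the identity truncated to $[-2\sigma,2\sigma]$. Next let
$v=w$, and let $\Theta_2$ be the piecewise linear function equal to
one on $[-\sigma,\sigma]$ and zero off $[-2\sigma,2\sigma]$. In both
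cases $|U|\le C\sigma\|\widetilde G\|_1$; the second uses
\eqref{eq:trace}.

By \eqref{eq:mono}, on each ray
\[
 \osc_{|s-D|\le\sigma}wJ\le\int\Theta_2'(s-D)\,wJ\,ds
     +C\int\Theta_1'(s-D)\,\widetilde GJ\,ds.
\]
The integral in the lemma, with $|\theta-\xi|$ replaced by its square,
is therefore at most $C\sigma\|\widetilde G\|_1$. With that factor
removed it is at most $C\|\widetilde G\|_1$, by \eqref{eq:trace}.
Apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:nearest}
For admissible $\Sigma$ and small $\omega>0$, there is a function
$\vartheta\ge0$ with $\int_\Omega\vartheta\le C\omega^{\nu/8}$ and the
following property. Put $\ell=\omega^{3/4}$. For $y\in\Omega$, the
initial directions of all minimizing geodesics $\gamma$ from $y$ with
\begin{equation}\label{eq:nearest}
 D(\gamma(\ell))\le D(y)-\ell+4\omega
\end{equation}
form a set of diameter at most $\vartheta(y)$.
\end{lemma}
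\begin{proof}
For $\tau\le\omega^2$ put $b=P_\tau\min(D,3)$ and
$q=1-|\nabla b|^2\ge0$. By (F5), $|b-D|\le C\omega$ on $B(x_0,0.03)$.
Since $q\le2\nabla D\cdot\nabla(D-b)$ there, \eqref{eq:ibp} gives
$\int\zeta q\le C\omega$. Integrate Bochner's inequality
$2|\Hess b|^2\le(\partial_\tau-\Delta)q$ against $\zeta$ over
$[\omega^2/2,\omega^2]$. For some $\tau$ in this interval,
$\int\zeta|\Hess b|^2\le C/\omega$.

For this $b$, the function $H$ of Lemma~\ref{lem:slope} has
$\|\ell H\|_{L^2(\Omega)}\le C\omega^{1/4}$. Under \eqref{eq:nearest},
that lemma gives
\[
 |\gamma'(0)+\nabla b(y)|^2\le2(1+\gamma'(0)\cdot\nabla b(y))
 \le C\omega^{1/4}+C(\ell H(y))^\nu.
\]
Let $\vartheta$ be twice the square root of the right side.
\end{proof}

\section{Local cancellation at a maximizing radius}\label{sec:cancel}
Choose $\lambda_0=t_1-CL$ so that $F\ge\lambda_0+L$ on $\Omega$. Put
$\pi(\rho)=\Lambda L\dist(\rho,[1,1.001])^2$ and
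\[
 \Psi(y)=\max\Bigl\{\lambda_0,\ \max_{0.97\le\rho\le1.03}
 \frac{\int_{B(y,\rho)}f-\pi(\rho)}{V(y,\rho)}\Bigr\},\qquad y\in\Omega.
\]
Then $\Psi\le F$, with equality on $S$. Hence $\nabla\Psi=\nabla F$
almost everywhere on $S$.

Write $\delta_j=2^{-j}$. Define $\Psi_N$ in the same way, with soft
balls of width $\delta_N$ in numerator and denominator. These functions
are uniformly Lipschitz and converge uniformly to $\Psi$. For $y$ in
$\Omega_N=\{\Psi_N>\lambda_0\}$, put $\lambda=\Psi_N(y)$ and let
$\rho$ be a maximizer. All averages involved are at most $t_1+CL$, by
\eqref{eq:levels}. A large dimensional $\Lambda$ therefore ensures
\begin{equation}\label{eq:maximizer}
 \rho\in[0.99,1.01],\qquad |\lambda-t_1|\le CL,\qquad
 \int_{B(y,\rho-\delta_N)}(t_1-f)_+\le CL.
\end{equation}
The last bound follows from $\int T_\rho(f-\lambda)=\pi(\rho)\ge0$.

\subsection{Walls}
Near the maximizing sphere, $t_1-f$ may be arbitrarily large compared
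with $L$. We isolate the region where this occurs.

\begin{lemma}\label{lem:wall}
For $0<\omega<0.01$ there is a compact set $\Sigma_\omega$,
independent of $y$ and $N$, such that
$d_{\Sigma_\omega}(y)\ge\rho-2\omega$ whenever $y\in\Omega_N$ and
$\delta_N\le\omega$. For $\delta\le c\omega$,
\[
 \int_{B_0\setminus\Sigma_\omega}\bigl(|f_\delta-t_1|+|\nabla f_\delta|
 +\delta^{-1}|f-f_\delta|\bigr)\le C\delta^{-\alpha}\omega^{-n}L.
\]
\end{lemma}
\begin{proof}
Put $s=c\omega$, $t'=t_1-C_1\omega^{-n}L$ and
$\Sigma_\omega=\{z\in\overline{B_0}:b_s^{t'}(z)\le5s\}$. At each
$z\in\Sigma_\omega$ one has
$P_{s^2}\1_{\{f\le t'\}}(z)\ge1-\Phi(5/\sqrt2)$. For small $c$, (F5)
gives $|\{f\le t'\}\cap B(z,\omega)|\ge c'\omega^n$. For large $C_1$,
\eqref{eq:maximizer} then excludes $d(y,z)\le\rho-2\omega$.

On $B_0\setminus\Sigma_\omega$, the second part of
Lemma~\ref{lem:layers} applies to all $t\le t'$ at scale $s$, and to all
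$t>t_3$ at scale $s_0$. Apply its first part to the remaining levels,
whose measure is at most $C\omega^{-n}L$.
\end{proof}

\subsection{Comparison of balanced kernels}
A \emph{kernel at $y$} is a function $k(d_y)$, where $k$ is a bounded
probability density on $[0.98,1.02]$. By \eqref{eq:trace},
\begin{equation}\label{eq:kerneltrace}
 \int kw\le C\int_{B(y,1.02)}(w+|\nabla w|)\qquad(w\ge0).
\end{equation}

\begin{theorem}\label{thm:cancel}
Let $\delta$ be dyadic and smaller than a dimensional constant, and let
$\delta_N<\delta$. There is $\cE_N\ge0$ with
$\|\cE_N\|_{L^{2n}(\Omega)}\le C\delta^{2\alpha}L$ such that the
following holds for almost every $y\in\Omega_N$. There are a kernel $k$
at $y$ and a number $v\in[C^{-1},C]$ with
\begin{equation}\label{eq:cancel}
 \Bigl|v\nabla\Psi_N(y)-\int_\R\int k\,(\chi^t-\1_{\{t<\lambda\}})\,
 \theta\,dz\,dt\Bigr|\le\cE_N(y).
\end{equation}
Here either $\chi^t=\chi_\delta^t$ for all $t$, or $\chi^t=\1_{E_t}$
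for all $t$ and $k\le1/\delta$. Moreover,
\begin{equation}\label{eq:size}
 |\nabla\Psi_N|\le C(L+\delta^{-\alpha}A+\cE_N)
 \quad\text{almost everywhere on }\Omega.
\end{equation}
\end{theorem}
\begin{proof}
Write $\delta=\delta_{j_0}$ and $f_j=f_{\delta_j}$. The function
$W(s)=\int T_s(f-\lambda)-\pi(s)$ has an interior maximum at $\rho$.
For $j_0\le j<N$, the intermediate value theorem gives an interval in
$[\rho-\delta_j,\rho+\delta_j]$, of length at least $\delta_j$, at whose
ends $W$ takes equal values. Let $k_j$ be the mean of $\partial_sT_s$
over this interval, and put $k_N=\partial_\rho T_\rho$. These kernels
are supported in $\{|d_y-\rho|\le2\delta_j\}$ and satisfy
\begin{equation}\label{eq:balance}
 k_j\le\delta_j^{-1},\qquad
 \int k_j(f-\lambda)=\pi'(\rho)+O(\delta_jL).
\end{equation}
Put $\Pi_j=\int k_j(f-\lambda)\theta$. At a differentiability point of
$\Psi_N$, its gradient equals that of the touching function with fixed
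$\rho$. Thus \eqref{eq:soft} gives $\Pi_N=v\nabla\Psi_N(y)$, with
$v=\int T_\rho$.

\emph{Active indices.}
Put $\omega_j=\delta_j^\beta$, $\omega_j'=\omega_j^\beta$,
$R_j=\{|d_y-\rho|\le3\delta_j\}$ and
\[
 G_j=\sum_{i=j}^{j+1}\bigl(|\nabla f_i|+\delta_j^{-1}|f-f_i|\bigr).
\]
Call $j\in[j_0,N)$ a \emph{wall index} if
$d_{\Sigma_{\omega_j}}(y)\le\rho+2\omega_j$. Call it \emph{heavy} if it
is not a wall index and $\int_{R_j}G_j\ge\delta_j^{1/8}L$. Indices of
either kind are \emph{active}.

For $j<l\le N$, telescope $f-f_j$ through $f_{j+1},\dots,f_l$ and apply
\eqref{eq:trace} to $|f_{i+1}-f_i|$ at width $\delta_i$. On each ray,
\begin{equation}\label{eq:telescope}
 \int(k_j+k_l)|f-f_j|J\,ds
 \le C\sum_{j\le i<l}\int_{|s-\rho|\le3\delta_i}G_iJ\,ds.
\end{equation}
Let $j$ be active, and let $l$ be the next active index, or $N$ if
there is none. After integration in $\theta$, the terms with $j<i<l$
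total at most $C\delta_j^{1/8}L$. We claim that
\begin{equation}\label{eq:mass}
 \int(k_j+k_l)|f-\lambda|\le C\delta_j^{-\alpha}L.
\end{equation}
By \eqref{eq:balance}, it suffices to bound the integrals of $f^+$.
For $k_j$ and $k_{j+1}$, use \eqref{eq:plus}, \eqref{eq:kerneltrace}
and $k_i\le\delta_i^{-1}$. If $l>j+1$, use
$f^+\le f_{j+1}^++|f-f_{j+1}|$ and start \eqref{eq:telescope} at $j+1$.
This proves \eqref{eq:mass}.

For any unit vector $\xi$, \eqref{eq:balance} gives
\begin{equation}\label{eq:increment}
 \Pi_l-\Pi_j=\int(k_l-k_j)(f-\lambda)(\theta-\xi)+O(\delta_jL).
\end{equation}
Both kernels are probability densities in $s$. By
\eqref{eq:telescope}, a set $\Gamma$ of directions contributes to this
integral at most
\begin{equation}\label{eq:Gamma}
 C\int_\Gamma|\theta-\xi|\Bigl(\int_{|s-\rho|\le3\delta_j}G_jJ\,ds
 +\osc_{|s-\rho|\le3\delta_j}(f_j-\lambda)J\Bigr)d\theta+C\delta_j^{1/8}L.
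\end{equation}
Fix a Lipschitz cutoff $\zeta_0$, equal to one on $B(x_0,1.04)$ and
supported in $B_0$. Set
\begin{align*}
 \cO_j(\Sigma,\sigma,\omega)={}&\cO_{\Sigma,\sigma}
 \bigl[G_j\1_{B_0\setminus\Sigma_\omega},\
 \zeta_0\min(1,d_{\Sigma_\omega}/\omega)(f_j-t_1)\bigr]\\
 &+\cO_{\Sigma,\sigma}[0,L\zeta_0].
\end{align*}
This function of $y$ involves neither $\rho$ nor $\lambda$. For
$\omega\in\{\omega_j,\omega_j'\}$, Lemmas~\ref{lem:sweep}
and~\ref{lem:wall} give
\begin{equation}\label{eq:Oj}
 \int_\Omega\cO_j(\Sigma,\sigma,\omega)
 \le C\sigma^{1/2}\delta_j^{-\alpha}\omega^{-n-1}L.
\end{equation}

\emph{Heavy indices.}
The shell $R_j$ has distance at least $\omega_j$ from
$\Sigma_{\omega_j}$. For almost every $z\in R_j$, take
$\xi=-\nabla d_z(y)$ and all directions in \eqref{eq:Gamma}. Then
\[
 |\Pi_l-\Pi_j|\le C\cO_j(\{z\},6\delta_j,\omega_j)(y)+C\delta_j^{1/8}L.
\]
Average against $G_j(z)\,dz$ on $R_j$. The first term on the right may
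be replaced by
\[
 \frac C{\delta_j^{1/8}L}
 \int_{B_0\setminus(B(x_0,0.9)\cup\Sigma_{\omega_j})}
 \cO_j(\{z\},6\delta_j,\omega_j)(y)\,G_j(z)\,dz.
\]
Since $\omega_j^{n+1}=\delta_j^{1/16}$, its integral over $\Omega$ is
at most $C\delta_j^{1/4-2\alpha}L$.

\emph{Wall indices.}
If $j$ is a wall index at some point, then both $\Sigma_{\omega_j}$ and
$\Sigma=\Sigma_{\omega_j}\cup\Sigma_{\omega_j'}$ are admissible. Take
$\xi=-\nabla d_{\Sigma_{\omega_j}}(y)$. Let $\Gamma$ consist of the
directions whose minimizing rays, while in $R_j$, stay at distance at
least $\omega_j'$ from $\Sigma_{\omega_j'}$. Since
$|d_{\Sigma_{\omega_j}}(y)-\rho|\le2\omega_j$, the first term of
\eqref{eq:Gamma} is at most
$C\cO_j(\Sigma_{\omega_j},3\omega_j,\omega_j')(y)$. By \eqref{eq:Oj},
its integral is at most $C\omega_j^{7/16}\delta_j^{-\alpha}L$.

Also $d_\Sigma(y)\ge\rho-2\omega_j'$. Hence $\xi$ and every direction
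outside $\Gamma$ satisfy \eqref{eq:nearest} for $\Sigma$, with
$\omega=\omega_j'$. By Lemma~\ref{lem:nearest} and \eqref{eq:mass},
these directions contribute at most
$C\vartheta(y)\delta_j^{-\alpha}L$ to \eqref{eq:increment}. The
integral of this bound is at most $C\delta_j^{\beta^2\nu/8-\alpha}L$.

\emph{Summation.}
Recall that $\beta^2\nu/8=8n\alpha$. Add the preceding majorants and
truncate them by \eqref{eq:mass}. We obtain functions $e_j$ on $\Omega$
such that $|\Pi_l-\Pi_j|\le e_j(y)$ whenever $j$ is active at $y$, and
\[
 \|e_j\|_1\le C\delta_j^{(8n-2)\alpha}L,\qquad
 \|e_j\|_\infty\le C\delta_j^{-\alpha}L.
\]
Thus $\|e_j\|_{2n}\le C\delta_j^{2\alpha}L$. Put
$\cE_N=\sum_je_j+C\delta^{1/8}L$.

Let $l_0$ be the first active index, or $N$ if there is none, and take
$k=k_{l_0}$. Then $|\Pi_N-\Pi_{l_0}|\le\sum_je_j(y)$. If $l_0=j_0$,
this is \eqref{eq:cancel} with $\chi^t=\1_{E_t}$. Otherwise
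\eqref{eq:telescope} gives $\int k|f-f_\delta|\le C\delta^{1/8}L$, and
\eqref{eq:cancel} holds with $\chi^t=\chi_\delta^t$.

In both cases $\widetilde f=\int_0^\infty\chi^t\,dt$ satisfies
$|\int k(\widetilde f-\lambda)|\le CL$. For $t>t_3$,
Lemma~\ref{lem:layers} and \eqref{eq:kerneltrace} give
$\int k\chi^t\le C\delta^{-\alpha}p_t$. Hence
$\int k(\widetilde f-\lambda)_+\le C(L+\delta^{-\alpha}A)$, and the same
bound follows for the negative part. This proves \eqref{eq:size}, since
$\nabla\Psi_N=0$ almost everywhere off $\Omega_N$.
\end{proof}

\section{A common direction for the level sets}
Assume now that $m>0$, and put $a=A/m$. Fix $0<\eps<10^{-4}$.

\begin{lemma}\label{lem:common}
There are $K_0$ and $\eps_1>0$, depending only on $n$ and $\eps$, such
that the following holds if $a\le\eps_1$. There are a smooth
$1$-Lipschitz function $b$ with $b(x_0)=0$ and a set $\cB$ with
$|\cB|\le C_\eps a$, having these properties.
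\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $\int_{B(x_0,5)}|\Hess b|\le\eps$. Every minimizing
geodesic of length $\ell\le2$ from $y\in B(x_0,5)\setminus\cB$ satisfies
\[
 |b(\gamma(\ell))-b(y)-\ell\,\gamma'(0)\cdot\nabla b(y)|\le\eps\ell.
\]
\item From every $y\in B(x_0,5)$ there are minimizing geodesics of
length $2$ along which $b$ increases, respectively decreases, by at
least $2-\eps$.
\item Call $t$ \emph{regular} if $|h_t|>10$ or $p_t\le\eps_1$. For
regular $t$, $\delta\le\eps/5$ and
$Z_t=B(x_0,5)\cap\{|b-h_t|>2\eps\}$,
\[
 \delta^\alpha\cN_\delta^t(Z_t)+\int_{Z_t}\bigl(|\1_{E_t}-\1_{\{b>h_t\}}|
 +|\chi_\delta^t-\1_{\{b>h_t\}}|\bigr)\le Cp_t.
\]
The irregular levels have measure at most $A/\eps_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose $K$ large in terms of $\eps$, and then $\eps_1$ small. Put
$s_1=\eps/5$, $B_*=B(x_0,20K)$ and $K_0=(20K+11)/s_1$. Call $t$
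\emph{flat} if $|h_t|\le10$ and $p_t\le\eps_1$.

Fix a flat level and decrease $s$ from $s_0$ to $s_1$. As long as
$|b_s^t-b_{s_0}^t|\le1$ on $B_*$, the indicator in $Q^t$ equals one
there. So $\int_{B_*}|b_s^t-b_{s_0}^t|\le C_{K,\eps}\sqrt{p_t}$. The
difference is $2$-Lipschitz. For small $\eps_1$, continuity in $s$
therefore gives
\begin{equation}\label{eq:stable}
 |b_s^t-b_{s_0}^t|\le\eps/4\quad\text{on }B_*\qquad(s_1\le s\le s_0).
\end{equation}
Choose one such $s$ for which $b^t:=b_s^t$ satisfies
\[
 \int_{B_*}(1-|\nabla b^t|^2+|\Hess b^t|^2)\le C_{K,\eps}p_t.
\]
The $L^2$ maximal inequality gives a set $\cB_t$ with
$|\cB_t|\le C_{K,\eps}p_t$, such that on $B(x_0,5)\setminus\cB_t$ the
error in Lemma~\ref{lem:slope} is at most $\ell\min(\eps,1/K)$ for all
$\ell\le K$.

Choose $t_*\in(t_1,t_3)$ with $p_{t_*}\le a$. This level is flat. Put
$b=b^{t_*}-b^{t_*}(x_0)$ and $\cB=\cB_{t_*}$. Then (i) holds, and
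Lemma~\ref{lem:long} for $\pm b$ gives (ii).

Let $t\ge t_*$ be flat. Then $b^t\le b^{t_*}+1$ on $B_*$, while
$|b^t-b^{t_*}|\le C$ on $B(x_0,5)$. From each $y\in B(x_0,5)$,
Lemma~\ref{lem:long} gives a minimizing geodesic of length $K$ along
which $b$ decreases by at least $K-1$. Along it $b^t$ decreases by at
least $K-C$. If $y\notin\cB\cup\cB_t$, both gradients at $y$ are thus
within $CK^{-1/2}$ of $-\gamma'(0)$. For $t<t_*$ use an ascending
geodesic. In either case
\[
 \int_{B(x_0,5)}|\nabla(b^t-b)|\le CK^{-1/2}+C_{K,\eps}\eps_1.
\]
By Poincar\'e and the Lipschitz bound, our choices make the oscillation
of $b^t-b$ on $B(x_0,5)$ at most $\eps/4$. With \eqref{eq:stable}, this
gives $|b_{s_1}^t-(b-h_t)|\le\eps$ there. Hence (iii) follows from
Lemma~\ref{lem:layers} with $s=s_1$. If $|h_t|>10$, use $s=s_0$.
\end{proof}

A \emph{half-space function at height $h$} is a Borel function
$0\le H\le1$ equal to $\1_{\{b>h\}}$ wherever $|b-h|>3\eps$.

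\begin{lemma}\label{lem:flux}
For $y\in B(x_0,3)\setminus\cB$, every kernel $k$ at $y$ and every such
$H$ satisfy
\[
 \Bigl|\int k\,\theta\cdot\nabla b(y)\Bigr|\le C\eps,\qquad
 \int kH\,\theta\cdot\nabla b(y)\ge c\,\1_{\{|h-b(y)|\le0.95\}}-C\eps.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:common}(i), the mean slope of $b$ on the part
$[s/2,s]$ of a minimizing ray is $\theta\cdot\nabla b(y)+O(\eps)$. Its
slope at $s$ differs from this by at most $\int_{s/2}^s|\Hess b|$.
Using (F1), we obtain
\[
 \int k\,|\theta\cdot\nabla b(y)-\nabla d_y\cdot\nabla b|\le C\eps.
\]
Also $\int k\,\nabla d_y\cdot\nabla b
=\int(\int_{d_y}^\infty k)\,\Delta b=O(\eps)$. This proves the first
estimate.

Suppose $h\ge b(y)$. By (i), $\theta\cdot\nabla b(y)\ge-C\eps$ wherever
$kH>0$. Let $z$ be the end of the ascending geodesic in (ii). Along
every minimizing geodesic from $y$ to $B(z,0.005)$,
\[
 b(\gamma(s))-b(y)\ge s-0.01-\eps.
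\]
If $h-b(y)\le0.95$, these rays have $H=1$ and
$\theta\cdot\nabla b(y)\ge1/2$ on the support of $k$. By (F1), their
total $k$-mass is at least $cV(z,0.005)\ge c$. This gives the second
estimate. If $h<b(y)$, apply the same argument to $1-H$ and $-b$, and
use the first estimate.
\end{proof}

\begin{proposition}\label{prop:positive}
If $a$ is sufficiently small in terms of $\eps$, there is $\cE\ge0$
with $\|\cE\|_{L^{2n}(\Omega)}\le CA$ such that, almost everywhere,
\begin{align*}
 |\nabla\Psi|&\le C(m+\cE)&&\text{on }\Omega,\\
 \nabla\Psi\cdot\nabla b&\ge c(t_2-t_1)-C\eps m-C\cE
 &&\text{on }\{\Psi>\lambda_0\}\setminus\cB.
\end{align*}
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:cancel} with dyadic $\delta\asymp a^{1/(2\alpha)}$.
Then $\delta^{2\alpha}L\le CA$ and $\delta^{-\alpha}A\le C\sqrt a\,m$,
so \eqref{eq:size} gives the first bound for $\Psi_N$.

Let $y\in\Omega_N\setminus\cB$. For regular $t$, let $H_t$ be the
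half-space function at height $h_t$ that equals $\chi^t$ on
$\{|b-h_t|\le3\eps\}$. Apply \eqref{eq:kerneltrace} to
$|\chi_\delta^t-\1_{\{b>h_t\}}|$, multiplied by a cutoff in $|b-h_t|$
rising from zero at $2\eps$ to one at $3\eps$. For either choice of
$\chi^t$, Lemma~\ref{lem:common}(iii) gives
$\int k|\chi^t-H_t|\le C\eps^{-1}\delta^{-\alpha}p_t$. Replacing
$\chi^t$ by $H_t$ in \eqref{eq:cancel}, and discarding irregular levels,
therefore costs at most $C_\eps\sqrt a\,m\le\eps m$.

Take the scalar product with $\nabla b(y)$. If $t<\min(t_1,\lambda)$,
then $H_t-1\le0$ is supported in $\{b<-0.8\}$, where
$\theta\cdot\nabla b(y)<0$ on the support of $k$. If
$t>\max(t_3,\lambda)$, then $H_t\ge0$ is supported in $\{b>1\}$, where
this scalar product is positive. All these levels contribute
nonnegatively. The remaining levels have measure at most $Cm$. By
Lemma~\ref{lem:flux}, each contributes at least
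$c\1_{\{t_1<t<t_2\}}-C\eps$. This proves the second bound for $\Psi_N$.

Let $\cE$ be a weak $L^{2n}$ limit of a subsequence of $\cE_N$. Both
inequalities pass to the limit, since every compact subset of
$\{\Psi>\lambda_0\}$ eventually lies in $\Omega_N$.
\end{proof}

\section{Growth along a geodesic}\label{sec:growth}
For $x\in S$ put $\lambda=F(x)$, and let $r\in[1,1.001]$ be a
maximizing radius. Let $\gamma$ be the ascending geodesic from $x$ in
Lemma~\ref{lem:common}(ii). We first treat distances bounded below.

\begin{lemma}\label{lem:far}
Fix $0<\ell_0\le10^{-4}$. For $\ell_0\le s\le2$ and
$y\in B(\gamma(s),\eps)$,
\[
 \fint_{B(y,r)}\min(f,t_3)-\lambda
 \ge c\ell_0(t_2-t_1)+cm\1_{\{s\ge1/2\}}-o(1)m.
\]
Here $o(1)$ depends only on $n,\ell_0,\eps$ and tends to zero with
$\eps$, provided $a$ is sufficiently small in terms of $\eps$.
\end{lemma}
\begin{proof}
For a half-space function $H$ at height $h$, put
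$U(z)=\fint_{B(z,r)}H$. Apply \eqref{eq:soft} and Lemma~\ref{lem:flux}
to soft balls, and let their width tend to zero. Then $|\nabla U|\le C$,
and
\[
 \nabla U\cdot\nabla b\ge c\1_{\{|h-b|\le0.95\}}-C\eps
 \quad\text{almost everywhere on }B(x_0,3)\setminus\cB.
\]
Cut $[0,s]$ into pieces of length between $\ell_0$ and $2\ell_0$, and
apply Lemma~\ref{lem:integrate} to each. If $|h|\le0.9$, the indicator
equals one on the balls used for all pieces in $[0,0.04]$. If
$0.9\le h\le1.1$, it does so for all pieces in $[0.2,0.5]$. Hence
\begin{equation}\label{eq:U}
 U(y)-U(x)\ge c\ell_0\1_{\{|h|\le0.9\}}
 +c\1_{\{s\ge1/2,\ -0.9\le h\le1.1\}}-o(1).
\end{equation}

For regular $t$, let $U_t$ correspond to the half-space function at
height $h_t$ that equals $\1_{E_t}$ on $\{|b-h_t|\le3\eps\}$. By
\eqref{eq:levels} and Lemma~\ref{lem:common}(iii), the left side of the
asserted inequality is at least
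\[
 \int_{\{t<t_3,\ t\text{ regular}\}}(U_t(y)-U_t(x))\,dt-C_\eps A.
\]
The levels in $(t_1,t_3)$ give the required gain by \eqref{eq:U}.

Let $t<t_1$ be regular. If $h_t\le b(x)-r+\ell_0/2$, then $U_t(y)=1$
for small $\eps$, so the contribution is nonnegative. Otherwise,
consider the ball of radius $\ell_0/8$ centered at distance
$r-\ell_0/8$ along the descending geodesic from $x$. It lies in
$B(x,r)\cap\{b<h_t-2\eps\}$, so
$\ell_0^n\le C(|B(x,r)\setminus E_t|+p_t)$. As in
\eqref{eq:maximizer}, $\int_{B(x,r)}(t_1-f)_+\le Cm$. These levels
therefore have measure at most $C\ell_0^{-n}m$, and by \eqref{eq:U}
they lose at most $o(1)m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We choose dimensional constants in the order
$\ell_0,\kappa,\eps,c_*,a_0$. The choice of $\eps$ determines $K_0$.

If $A>a_0m$, apply \eqref{eq:size} with a fixed $\delta$ and let
$N\to\infty$. This gives $\int_\Omega|\nabla\Psi|\le CL\le C_{a_0}A$,
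and we take $S'=\varnothing$.

Suppose $a\le a_0$. Put $e=\1_\Omega(\cE/m+\1_\cB)$ and
\[
 S'=\{x\in S\setminus\cB:M(e^{2n})(x)\le\eps^{2n}\}.
\]
The weak maximal inequality gives $|S\setminus S'|\le C_\eps a$. By
Proposition~\ref{prop:positive},
\[
 \int_S|\nabla F|\le Cm|S'|+C_\eps A.
\]
It remains to show that each $x\in S'$ has growth $g$, where $g\ge cm$
depends only on the cell.

Morrey's inequality gives, with $C$ independent of $\eps$,
\begin{equation}\label{eq:morrey}
 |\Psi(y)-\Psi(z)|\le Cm\sqrt{\sigma\,d(y,z)}
 \qquad(y,z\in B(x,\sigma),\ \sigma\le10^{-3}).
\end{equation}
Since $\Psi(x)\ge\lambda_0+m$, we can fix $\ell_0\le10^{-4}$ so that
$\Psi>\lambda_0$ on $B(x,10\ell_0)$. Lemma~\ref{lem:far} gives a
dimensional $c_1>0$ such that, for all small $\eps$,
\begin{equation}\label{eq:far}
 \min(F,t_3)\ge\lambda+c_1m\quad\text{on }B(\gamma(s),\eps)
 \qquad(1/2\le s\le2).
\end{equation}
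Put $\kappa=c_1/16$ and $s_+=2$, and require $c_*\le\eps/6$.

The ball $B(\gamma(2),2c_*)$ lies in $\{b>1.5\}$. By
Lemma~\ref{lem:common}(iii), the integral of $(t_3-f)_+$ over it is at
most $C_\eps A$. For small $a_0$ this gives
\[
 \mu(2)\ge t_3-C_{\eps,c_*}A\ge\lambda+c_1m/2.
\]
Condition (3) of the growth definition thus holds for every
$g\le c_1m/4$.

\emph{Few interior levels: $t_2-t_1<\kappa m$.}
Take $g=c_1m/4$ and $s_-=1/2$. Condition (1) follows from
\eqref{eq:far}. For $0.45\le s\le0.5$, \eqref{eq:levels} and
$\lambda\ge t_1-CA$ give
\[
 \mu(s)\le t_2+C_{c_*}A\le\lambda+\kappa m+C_{c_*}A<\lambda+gs.
\]
This is condition (2).

\emph{Many interior levels: $t_2-t_1\ge\kappa m$.}
Since $x\notin\cB$, Lemma~\ref{lem:common}(i)--(ii) gives
$b(\gamma(s))-b(x)\ge(1-3\eps)s$ for every $s\le2$. Apply
Lemma~\ref{lem:integrate} to $\Psi/(Cm)$, using
Proposition~\ref{prop:positive} and the definition of $S'$. For small
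$\eps$,
\[
 \Psi(\gamma(s))\ge\lambda+c\kappa ms\qquad(0<s\le\ell_0).
\]
For small $c_*$, \eqref{eq:morrey} retains half of this gain on
$B(\gamma(s),3c_*s)$, where $F\ge\Psi$. For $\ell_0\le s\le2$,
Lemma~\ref{lem:far} gives $F\ge\lambda+c\ell_0\kappa m$ on
$B(\gamma(s),3c_*s)$. Hence condition (1) holds for all $0<s\le2$, with
$g=c_2m$ and a dimensional $c_2\le c_1/4$. Finally,
$\mu(s)\to f(x)<\lambda$ as $s\to0$. Condition (2) therefore holds for
sufficiently small $s_-$.
\end{proof}

\section{Scope and further questions}
A negative lower Ricci bound does not suffice. On hyperbolic $n$-space,
a nonzero $f\in C_c^\infty$ has $Mf\asymp e^{-(n-1)d_o}$ at infinity,
for any base point $o$. Thus $Mf$ tends to zero but is not integrable.
The inequality $\Per(E)\ge(n-1)|E|$ for bounded sets and coarea give
$\|\nabla Mf\|_1=\infty$.

We have not tracked the growth of $C_n$. The proof uses a smooth
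metric; nonsmooth $\mathrm{RCD}(0,n)$ spaces and continuity of
$f\mapsto\nabla Mf$ are not treated.

\appendix
\section{A summable price for the level sets}\label{app:price}
Fix a bounded set $E$, neither null nor conull, and omit the index $t$.
Put $\tau=s^2$, $w=P_\tau\1_E$, $b=\sqrt{2\tau}\,\Phi^{-1}(w)$ and
$q=1-|\nabla b|^2\in[0,1]$. The heat equation and $II''=-1$ give
\begin{equation}\label{eq:pde}
 (\partial_\tau-\Delta)b=\frac{bq}{2\tau},\qquad
 (\partial_\tau-\Delta)I(w)=\frac{(1-q)I(w)}{2\tau}.
\end{equation}

\begin{proposition}\label{prop:carleson}
One has $\int_0^\infty\int_XQ\,dy\,s^{-2}ds\le C_{K_0}\Per(E)$.
\end{proposition}
\begin{proof}
Assume $\Per(E)<\infty$. Approximation of $\1_E$ in (F6) gives
$\int I(w)\le\sqrt{2\tau}\Per(E)$. Integrate the second equation in
\eqref{eq:pde} against cutoffs from (F2) with radii tending to
infinity. Then
\[
 \frac d{d\tau}\Bigl(\tau^{-1/2}\int I(w)\Bigr)
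 =-\frac12\tau^{-3/2}\int I(w)q,
\]
and hence
\begin{equation}\label{eq:defect}
 \int_0^\infty\tau^{-3/2}\int_XI(w)q\,dy\,d\tau\le2\sqrt2\Per(E).
\end{equation}
Bochner's formula and the first equation in \eqref{eq:pde} give
\begin{equation}\label{eq:bochner}
 2|\Hess b|^2\le(\partial_\tau-\Delta)q
 +\tau^{-1}(q+b\,\nabla b\cdot\nabla q).
\end{equation}

Let $r$ be dyadic and let $z$ belong to a maximal $r$-separated set.
Suppose that $|b_s|\le K_0s$ somewhere on $\overline B(z,r)$ for some
$s\in[r,2r]$, and take the least such $s$. Apply the monotonicity in
(F5) to $w$ and $1-w$, and then the spatial Lipschitz bound. On
$\mathcal C=B(z,2r)\times[s^2,16r^2]$ we obtain $|b|\le C_{K_0}r$ and
$I(w)\ge c_{K_0}$.

Test \eqref{eq:bochner} on $\mathcal C$ with a product cutoff $\eta$,
equal to one on $B(z,r)\times[s^2,4r^2]$ and vanishing on the lateral
and final boundaries. The initial boundary term is nonpositive.
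Integrating the drift term by parts bounds it by
\[
 C_{K_0}\iint_{\mathcal C}(r^{-2}q+r^{-1}\eta q|\Hess b|).
\]
Absorb the Hessian term, using $q^2\le q$. This leaves
$\iint\eta|\Hess b|^2\le C_{K_0}r^{-2}\iint_{\mathcal C}q$. Also
$|\partial_sb_s|\le2s|\Delta b|+|b|q/s$ by \eqref{eq:pde}. Therefore
\[
 \int_r^{2r}\int_{B(z,r)}Q\,dy\,\frac{ds}{s^2}
 \le C_{K_0}\iint_{\mathcal C}\tau^{-3/2}I(w)q\,dy\,d\tau.
\]
The cylinders have bounded overlap. Sum and apply \eqref{eq:defect}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
Let $\psi$ be the square of a smooth function supported in $[-2,2]$,
with $\psi\ge1$ on $[-1,1]$. For $0<\sigma\le s$, let $\eta$ be
$1-(d_Z-2\sigma)/s$ truncated to $[0,1]$. Then $\eta=1$ on $Z$,
$\eta=0$ where $d_Z\ge3s$, and $\partial_\sigma\eta\ge2|\nabla\eta|$.
Put $u=b_\sigma/\sigma$ and $Y(\sigma)=\int\eta\psi(u)$. Differentiate
$Y$ and add $0=\sigma\int\dv(\eta u\psi(u)\nabla b_\sigma)$. This gives
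\begin{align*}
 \sigma Y'={}&Y+\sigma\int\psi\,(\partial_\sigma\eta
       +u\nabla\eta\cdot\nabla b_\sigma)\\
 &+\int\eta\bigl[\psi'\partial_\sigma b_\sigma-(\psi+u\psi')q
       +\sigma u\psi\Delta b_\sigma\bigr].
\end{align*}
The first integral is nonnegative. Since $\psi+|\psi'|\le C\sqrt\psi$,
Young's inequality bounds the absolute value of the second by
$\alpha Y+C\int\eta Q$. Thus
$(\sigma^{\alpha-1}Y)'\ge-C\sigma^{\alpha-2}\int\eta Q$, and
\[
 |Z\cap\{|b_\sigma|\le\sigma\}|\le Y(\sigma)
 \le\sigma^{1-\alpha}Y_0,\qquad Y_0=s^{\alpha-1}Y(s)+Cp_t.
\]
This yields $\int_Z|\nabla\chi_\delta|\le C\delta^{-\alpha}Y_0$. Next,
$\chi_\sigma\to\1_E$ in $L^1_{\rm loc}$ as $\sigma\to0$, and
\[
 |\partial_\sigma\chi_\sigma|
 \le C\sigma^{-1}(\1_{\{|b_\sigma|\le\sigma\}}+Q).
\]
Integration over $(0,\delta)$ gives
$\int_Z|\1_E-\chi_\delta|\le C\delta^{1-\alpha}Y_0$.

Taking $s=1$ proves the first assertion. If $|b_s|>5s$ on $Z$, then
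$Y(s)=0$ and $\chi_s=\1_{\{b_s>0\}}$ on $Z$. The same estimates at the
widths $\delta$ and $s$ prove the second.
\end{proof}

\section{BV extension and absolute continuity}\label{app:BV}
Since $|D|f||\le|Df|$, we may assume $f\ge0$. For $f\in BV(X)$, heat
flow and cutoffs give compactly supported Lipschitz functions
$f_i\ge0$ with $f_i\to f$ in $L^1$ and
$\limsup\|\nabla f_i\|_1\le|Df|(X)$. By the weak maximal inequality,
$Mf_i\to Mf$ in measure. Corollary~\ref{cor:lip}, Poincar\'e's
inequality and local $BV$ compactness upgrade this to convergence in
$L^1_{\rm loc}$. Lower semicontinuity gives $|D(Mf)|(X)\le C|Df|(X)$.

Let $f\in W^{1,1}(X)$. We use a locality argument of the kind found in
\cite{LW} and \cite[Section~9]{Long}. Let $M_r$ and $M^r$ be the
maximal operators over radii at least $r$ and at most $r$,
respectively. By \eqref{eq:avggrad} and approximation, $M_rf$ is locally
Lipschitz. Outside an $\mathcal H^{n-1}$-null set, every $x$ is a
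Lebesgue point of $f$, with value $f^*(x)$ \cite{AFP}. At such a point
put $e=|f-f^*(x)|$. Almost everywhere,
\[
 \max(f,M_rf)\le Mf\le\max(f^*(x)+M^re,\ M_rf).
\]
On $B(x,s)$, radii in $[s,r]$ contribute to $M^re$ at most
$C\sup_{\rho\le2r}\fint_{B(x,\rho)}e$. By the weak maximal inequality,
radii below $s$ exceed any fixed positive threshold only on a set of
measure $o(V(x,s))$. The approximate upper limit of $M^re$ at $x$
therefore tends to zero with $r$.

It follows that $Mf$ has an approximate limit at $x$. If
$M_rf(x)\le f^*(x)$ for every $r$, this limit is $f^*(x)$. Otherwise it
is $M_{1/j}f(x)$ for all large integers $j$. By coarea, the derivative
of a $BV_{\rm loc}$ function gives no mass to the set where its
approximate limit is zero \cite{AFP}. Up to an $\mathcal H^{n-1}$-null
set, which $|D(Mf)|$ does not charge, $X$ is thus a countable union of
Borel sets on each of which $D(Mf)$ agrees with $Df$ or with some
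$D(M_{1/j}f)$. These measures are absolutely continuous. Hence
$Mf\in W^{1,1}_{\rm loc}(X)$, which completes the proof of
Theorem~\ref{thm:main}.

\end{document}
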